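\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\df}{\operatorname{def}}

\title[Continuous quasimorphisms on density preserving homeomorphisms]{Continuous quasimorphisms on the groups of density preserving homeomorphisms of surfaces}
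\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kim and Maruyama found infinitely many independent quasimorphisms on the group of density-preserving diffeomorphisms of the M\"obius band. Quasimorphisms of their type are known to extend to homeomorphisms of non-orientable surfaces in cases where they vanish on all disks.

We show that for every connected surface of area one, orientable or not, and every $0<b<1$, the group of all area-preserving homeomorphisms admits a continuous homogeneous quasimorphism which vanishes on a disk exactly when the area of the disk is at most $b$. It follows that the kernel of the mass flow is not simple on any compact surface. This answers Fathi's question for non-orientable surfaces, and gives a proof of the orientable case without Floer theory.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a connected surface with a positive smooth density $\omega$, and let $\mu$ be the associated area measure. We write $\Homeo_\mu(F)$ for the group of all $\mu$-preserving homeomorphisms, with the compact-open topology. For an open set $U\subset\Int F$, the groups $\Diff_{\omega,c}(U)\subset\Homeo_{\mu,c}(U)$ consist of the area-preserving diffeomorphisms and homeomorphisms with compact support in $U$.

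For orientable surfaces, homogeneous quasimorphisms on groups of area-preserving diffeomorphisms were constructed by Entov and Polterovich \cite{EP03} from Floer theory, and by Gambaudo and Ghys \cite{GG04} from braids. Kim and Maruyama \cite{KM24} carried the second construction over to the M\"obius band $M$. Their main theorem states that $\Diff_\omega(M,\partial M)_0$ has infinitely many linearly independent homogeneous quasimorphisms. Brandenbursky \cite{Bra26} then treated all closed non-orientable surfaces.

Less is known for homeomorphisms. Brandenbursky, K\k{e}dra, Marcinkowski and Shelukhin \cite{BKMS25} studied which Gambaudo--Ghys quasimorphisms extend continuously. On closed non-orientable surfaces of genus at least two, those which come from quasimorphisms vanishing on the braid group of a disk do extend \cite{Bra26}. The fine curve graph of Bowden, Hensel and Webb \cite{BHW22} gives quasimorphisms without any invariant measure, and B\"oke \cite{Bok26} obtained such quasimorphisms for $M$ and $\RR P^2$. All of these vanish on maps supported in disks. On the sphere, Jia and Webb \cite{JW25} used a graph of area-balanced curves to construct continuous quasimorphisms which vanish on disks of area up to any given bound below the total area.

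It is harder to find continuous quasimorphisms which do \emph{not} vanish on a given small disk. This is related to Fathi's question \cite{Fat80} of whether the kernel of the mass flow homomorphism, a simple group in dimensions at least three, is simple for surfaces. The answer is negative for the disk, by Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{CHS24}, and for all compact orientable surfaces, by their work with Mak and Smith \cite{CHMSS22}. The latter paper also provides, on the disk and the sphere, continuous quasimorphisms which detect small disks. These works use Floer-theoretic invariants which recover the Calabi invariant.

However, a non-orientable surface has no Calabi invariant: a disk carried around a one-sided curve returns reflected. In fact, Kim and Maruyama \cite{KM25} proved that the kernel of the smooth flux is simple for compact non-orientable surfaces with boundary. To our knowledge, Fathi's question has remained open for every non-orientable surface.

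We prove the following.

\begin{thm}\label{Thm:main}
Let $F$ be a connected surface with $\mu(F)=1$. It may be non-orientable or non-compact, and may have boundary. For every $b\in(0,1)$ there is a continuous homogeneous quasimorphism $q_b\colon\Homeo_\mu(F)\to\RR$ such that, for every open disk $D\subset\Int F$,
\begin{enumerate}
\item if $\mu(D)\le b$, then $q_b$ vanishes on $\Homeo_{\mu,c}(D)$;
\item if $\mu(D)>b$, then $q_b$ is unbounded on $\Diff_{\omega,c}(D)$.
\end{enumerate}
Moreover, $q_b(g)=0$ whenever $g$ is the identity on a connected open set of area greater than $1-b$.
\end{thm}

The value $b=0$ cannot occur (Remark~\ref{Rmk:sharp}). The theorem strengthens the main theorem of \cite{KM24} as follows.

\begin{cor}\label{Cor:dim}
For every open disk $D\subset\Int F$, the restrictions of the $q_b$, $0<b<\mu(D)$, to $\Diff_{\omega,c}(D)$ are linearly independent modulo homomorphisms. In particular, for every compact connected $F$, the group $\Diff_\omega(F,\partial F)_0$ admits continuum many linearly independent homogeneous quasimorphisms which extend continuously to $\Homeo_\mu(F)$.
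\end{cor}

Letting $b$ tend to zero, we obtain a homomorphism. Here $\ell^\infty\subset\RR^\NN$ is the subgroup of bounded sequences.

\begin{thm}\label{Thm:nonsimple}
Let $F$ be any connected surface and $D\subset\Int F$ an open disk. Put $\Gamma=\Homeo_\mu(F)$ if $\mu(F)<\infty$, and $\Gamma=\Homeo_{\mu,c}(\Int F)$ otherwise. There is a homomorphism $\Phi\colon\Gamma\to\RR^\NN/\ell^\infty$ whose restriction to $\Homeo_{\mu,c}(D)$ is surjective.

Consequently, no subgroup of $\Gamma$ containing $\Homeo_{\mu,c}(D)$ is perfect or simple. This applies to the kernel of the mass flow on every compact connected surface, and to $\Homeo_\mu(\RR P^2)$.
\end{thm}

\begin{rmk}
The non-simplicity for compact orientable surfaces is due to \cite{CHS24,CHMSS22}. In that case the proof is new, and so is the nature of the invariants. Since $q_b$ and $\Phi$ are defined on a group containing the orientation-reversing maps, they are unchanged under conjugation by a reflection, whereas the Calabi invariant changes sign.
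\end{rmk}

\subsection*{Organization and Strategy}
As in \cite{GG04,KM24}, we integrate over configurations of points. The difference is that we do not pass to braids, since a braid does not remember the area of the region in which it takes place. To each configuration we attach a graph of actual arcs, in the spirit of \cite{BHW22}, whose edges depend on area, as in \cite{JW25}.

Section~\ref{Sec:prelim} collects standard facts, including a version of the counting construction of Fujiwara \cite{Fuj98} and Bestvina--Fujiwara \cite{BF02}. In Section~\ref{Sec:hyp}, we prove that our graphs are hyperbolic, by adapting the unicorn paths of Hensel, Przytycki and Webb \cite{HPW15}. In Section~\ref{Sec:cocycle}, we integrate the counting functions and obtain continuous quasimorphisms which vanish on disks of area at most $b$.

Section~\ref{Sec:nonvanishing} shows that they need not vanish on larger disks. The test map runs through three representatives of one pseudo-Anosov class, supported in disks of three different areas. No area-preserving map can reverse the cyclic order of the three areas. The remaining error is controlled in the manner of Ishida \cite{Ish14}; like \cite{Bra26}, we keep the map fixed and concentrate the density.

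In Section~\ref{Sec:main}, we prove the results stated above. The passage from a sequence of quasimorphisms to a homomorphism follows an idea of \cite{CHMSS}, and the use of infinite products is related to Le Roux's work \cite{LeR10}. Section~\ref{Sec:bounded} proves a boundedness lemma used in Section~\ref{Sec:cocycle}.

\section{Preliminary}\label{Sec:prelim}

Restriction to the interior is a continuous homomorphism $\Homeo_\mu(F)\to\Homeo_\mu(\Int F)$. We therefore assume from now on that $F$ has no boundary. Except in the proof of Theorem~\ref{Thm:nonsimple}, we also assume $\mu(F)=1$, and we write $G=\Homeo_\mu(F)$.

\subsection{Quasimorphisms}
A function $q$ on a group is a \emph{quasimorphism} if its \emph{defect} $\df(q)=\sup_{g,h}|q(gh)-q(g)-q(h)|$ is finite. Its \emph{homogenization} $g\mapsto\lim_m q(g^m)/m$ is again a quasimorphism, and is \emph{homogeneous}, that is, a homomorphism on each cyclic subgroup. Homogeneous quasimorphisms are conjugation invariant and additive on commuting elements; see \cite{Cal09}. The next lemma is due to Shtern; see \cite[Proposition~1.3]{EPP12}.

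\begin{lem}\label{Lem:cont}
A homogeneous quasimorphism $q$ on a topological group is continuous if it is bounded near the identity.
\end{lem}
\begin{proof}
We have $m|q(h)-q(g)|\le|q(h^mg^{-m})|+\df(q)$. For fixed $m$, the element $h^mg^{-m}$ tends to the identity as $h\to g$.
\end{proof}

\subsection{Disks and densities}
We use the following standard facts. The first is Moser's theorem, and the third follows from it and the disk theorem.
\begin{itemize}
\item[(A1)] If a positive density $\omega'$ agrees with $\omega$ outside a compact subset of an open disk $D$, and has the same integral over $D$, then a diffeomorphism supported in $D$ carries $\omega'$ to $\omega$.
\item[(A2)] If $U$ is connected and open, then $\Diff_{\omega,c}(U)$ is transitive on $U$, and $U$ contains smooth closed disks of area arbitrarily close to $\mu(U)$.
\item[(A3)] A smooth closed disk can be moved into any open disk of larger area by an element of $\Diff_{\omega,c}(F)$.
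\item[(A4)] For an open disk $D$, the group $\Diff_{\omega,c}(D)$ is connected, and it is generated by elements supported in disks of arbitrarily small area \cite{Ban78}.
\end{itemize}
For compact $K\subset F$, duality gives $H_1(F,F\setminus K;\ZZ/2)\cong\check H^1(K;\ZZ/2)$. Hence the complement of a closed disk is connected, and the complement of a finite graph with first Betti number at most one has at most two components. In particular, if $g\in\Homeo_{\mu,c}(D)$ and $\mu(D)\le b$, then $g$ is the identity on a connected open set of area greater than $1-b$.

\subsection{Hyperbolic graphs}
Graphs carry the path metric $d$, and the distance between two sets of vertices is the minimum of the distances between their elements. The following criterion originates with Masur and Schleimer.

\begin{prop}[{\cite[Proposition~3.1]{Bow14}}]\label{Prop:guess}
Suppose that to all vertices $x,y$ of a connected graph we assign a connected subgraph $\cL(x,y)$ containing them. Suppose that, for some constant $h$,
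\begin{enumerate}
\item $\diam\cL(x,y)\le h$ whenever $d(x,y)\le1$;
\item $\cL(x,y)$ lies in the $h$-neighborhood of $\cL(x,v)\cup\cL(v,y)$ for all $x,y,v$.
\end{enumerate}
Then the graph is $\delta$-hyperbolic, where $\delta$ depends only on $h$.
\end{prop}

A \emph{$\lambda$-quasi-geodesic} is a map $\gamma$ from an interval of integers to the vertices such that $|m-n|/\lambda-\lambda\le d(\gamma(m),\gamma(n))\le\lambda|m-n|$. We use the \emph{Morse lemma} in the following form \cite[III.H.1]{BH99}. In a $\delta$-hyperbolic graph, two finite $\lambda$-quasi-geodesics whose corresponding endpoints are at distance at most $r$ have Hausdorff distance bounded in terms of $\delta$, $\lambda$ and $r$.

\subsection{Counting functions}
Let $W\ge1$ be an integer, and let $\cW$ be a set of oriented geodesic edge paths of a common length $L\ge2W$ in a $\delta$-hyperbolic graph. For an oriented edge path $\alpha$ of length $|\alpha|$, let $|\alpha|_\cW$ be the maximal number of non-overlapping subpaths of $\alpha$ which belong to $\cW$. Following \cite{Fuj98,BF02}, put
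\[
d^+(x,y)=\min_\alpha\big(|\alpha|-W|\alpha|_\cW\big),\qquad c(x,y)=d^+(y,x)-d^+(x,y),
\]
where $\alpha$ runs over the paths from $x$ to $y$. A path attaining the minimum is a \emph{minimizer}. Clearly $d^+$ satisfies the triangle inequality and $(1-W/L)\,d\le d^+\le d$. In particular, $c$ is $2$-Lipschitz in each variable.

\begin{lem}\label{Lem:count}
Minimizers are $2W$-quasi-geodesics. There is a constant $\Delta$ such that $|c(x,y)+c(y,v)-c(x,v)|\le\Delta$ for all vertices $x,y,v$, and $\Delta$ depends only on $\delta$ and $W$.
\end{lem}
\begin{proof}
Replace a subpath $\alpha'$ of a minimizer by a geodesic with the same endpoints $x',y'$. This destroys at most $|\alpha'|/L+2$ of the counted subpaths. By minimality,
\[
0\le d(x',y')-|\alpha'|+W(|\alpha'|/L+2),
\]
so $|\alpha'|\le2d(x',y')+4W$. This proves the first assertion.

By the Morse lemma and thinness of triangles, there is a vertex $o$ at bounded distance from each minimizer between two of $x,y,v$. Cutting a path at a vertex destroys at most one counted subpath. Thus $d^+(x,y)$ differs from $d^+(x,o)+d^+(o,y)$ by a bounded amount, and the same holds for the other ordered pairs. So $c(x,y)$ differs from $c(x,o)-c(y,o)$ by a bounded amount, and likewise for $c(y,v)$ and $c(x,v)$. All bounds depend only on $\delta$ and $W$.
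\end{proof}

For non-empty sets $S,S'$ of vertices, let $d^+(S,S')$ be the minimum of $d^+$ on $S\times S'$, and put $c(S,S')=d^+(S',S)-d^+(S,S')$. If $S$ and $S'$ have diameter at most one, then
\begin{equation}\label{Eqn:sets}
|c(S,S')|\le\frac WL\,d(S,S'),\qquad |c(S,S')-c(x,y)|\le2\quad(x\in S,\ y\in S').
\end{equation}

\section{Hyperbolicity of the fine arc graphs}\label{Sec:hyp}

Fix $b\in(0,1)$ and $k\ge9$, and let $P\subset F$ be a set of $k$ points.

\begin{const}[Fine arc graphs]
A \emph{vertex} is a topologically embedded compact arc in $F$ which meets $P$ exactly in its two endpoints. Vertices are not taken up to isotopy. In the graph $\cA(P)$, two vertices are adjacent if they are disjoint. The graph $\cA_b(P)$ has in addition an edge between distinct vertices $x,y$ whenever $F\setminus(x\cup y)$ has a component of area greater than $1-b$. We denote the metrics of $\cA(P)$ and $\cA_b(P)$ by $d^0_P$ and $d_P$, and omit $P$ when it is clear.
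\end{const}

Note that $d\le d^0$, that $d^0$ does not depend on $\mu$, and that each $g\in G$ induces an isomorphism $\cA_b(P)\to\cA_b(gP)$.

For compact $K\subset F$, let $\In(K)$ be the set of vertices contained in $K$, and $\Out(K)$ the set of vertices disjoint from $K$. Any path-connected set containing two points of $P$ contains a vertex. Since $k\ge9$, we obtain:
\begin{itemize}
\item[$(*)$] If $K$ is a finite graph with first Betti number at most one which contains at most six points of $P$, then $\Out(K)\neq\emptyset$.
\end{itemize}
Indeed, at least three points of $P$ lie in the at most two components of $F\setminus K$.

\begin{thm}\label{Thm:hyp}
The graph $\cA(P)$ is connected, and $\cA_b(P)$ is $\delta$-hyperbolic for a universal constant $\delta$.
\end{thm}
\begin{proof}
Let $x,y$ be vertices, and let $p\ne p'$ be endpoints of $x$ and $y$, respectively. A \emph{bridge} of $(x,y)$ with \emph{feet} $p,p'$ is a union $K=x'\cup y'$ of subarcs $x'\subset x$ and $y'\subset y$ starting at $p$ and $p'$, possibly reduced to points, such that
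\begin{itemize}
\item $x'\cap y'$ has at most two points;
\item $x'\cap y'\ne\emptyset$, or $x'=x$, or $y'=y$.
\end{itemize}
Then $\In(K)\ne\emptyset$, and $\Out(K)\ne\emptyset$ by $(*)$. Each vertex of $\In(K)$ is disjoint from each vertex of $\Out(K)$. So $S(K)=\In(K)\cup\Out(K)$ spans a connected subgraph of $\cA(P)$ of diameter at most two. Let $\cL(x,y)=\cL(y,x)$ be the subgraph of $\cA(P)$ spanned by all the sets $S(K)$, where $K$ is a bridge of $(x,y)$ with any feet. We apply Proposition~\ref{Prop:guess} to these subgraphs of $\cA_b(P)$.

\emph{Connectedness.} Fix feet $p,p'$, and parametrize $x,y$ by $[0,1]$ starting from them. Let
\[
\Omega=\{(s,t)\in[0,1]^2 : x[0,s]\cap y[0,t]\ne\emptyset\ \text{ or }\ \max(s,t)=1\}.
\]
This set is closed, and is preserved by increasing either coordinate. For $r\in[-1,1]$, let $(s_r,t_r)$ be the lowest point of $\Omega$ on the line $s-t=r$. By minimality, $x[0,s_r)\cap y[0,t_r)=\emptyset$, so $K_r=x[0,s_r]\cup y[0,t_r]$ is a bridge. Again by minimality, we cannot have both $s_r<s_{r'}$ and $t_r<t_{r'}$. Hence $|s_r-s_{r'}|+|t_r-t_{r'}|=|r-r'|$.

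A vertex of $\Out(K_r)$ therefore belongs to $\Out(K_{r'})$ for all $r'$ near $r$. So all the sets $S(K_r)$ lie in one component of $\cL(x,y)$. This component contains $x\in\In(K_1)$ and $y\in\In(K_{-1})$. Every bridge $K$ with feet $p,p'$ contains some $K_r$, so $S(K)$ meets this component. As the feet were arbitrary, $\cL(x,y)$ is connected. In particular, $\cA(P)$ is connected.

\emph{Condition (1).} If $x\cap y=\emptyset$, each bridge contains $x$ or $y$, so $\diam\cL(x,y)\le5$. If $x=y$, or if $F\setminus(x\cup y)$ has a component of area greater than $1-b$, then each vertex contained in $x\cup y$ is equal or adjacent to $x$. So $\diam\cL(x,y)\le4$.

\emph{Condition (2).} Let $K=x'\cup y'$ be a bridge with feet $p,p'$, and let $v$ be a vertex. Suppose first that $v$ has an endpoint $p''\notin\{p,p'\}$. Let $v'$ be the subarc of $v$ from $p''$ to its first point in $K$, or $v'=v$ if there is no such point. Then $x'\cup v'$ is a bridge of $(x,v)$ with feet $p,p''$, or $y'\cup v'$ is a bridge of $(y,v)$ with feet $p',p''$. Call this bridge $K'$. By $(*)$, some vertex misses $K\cup v'$. Hence $S(K)\cap S(K')\ne\emptyset$, and $S(K)$ lies within distance two of $\cL(x,v)\cup\cL(v,y)$.

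Suppose next that the endpoints of $v$ are $p$ and $p'$. Choose $\tilde v\in\Out(v)$, with an endpoint $p''$. The previous step gives a bridge $K'$ with $S(K)\cap S(K')\neq\emptyset$. By symmetry, assume that $K'$ is a bridge of $(x,\tilde v)$ with feet $p,p''$. Since $p'\notin\{p,p''\}$, the same step applies to $K'$ and $v$. So $S(K)$ lies within distance four of $\cL(x,v)\cup\cL(v,\tilde v)$. As $\diam\cL(v,\tilde v)\le5$, both conditions hold with $h=9$.
\end{proof}

\section{Gambaudo--Ghys type cocycles}\label{Sec:cocycle}

Let $X_k(F)$ be the space of ordered $k$-tuples of distinct points of $F$, with the probability measure $\mu^k$. We use the same letter for $z\in X_k(F)$ and its underlying set.

\subsection{The cocycle}
Fix a $k$-point set $P_0$, an integer $W\ge1$, and an oriented geodesic $w$ of length $L\ge2W$ in $\cA_b(P_0)$. We call $(b,P_0,W,w)$ a \emph{counting datum}. Let $c_z$ be the counting function on $\cA_b(z)$ associated with
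\[
\cW_z=\{gw: g\in G,\ gP_0=z\}.
\]
Then $c_{gz}(gx,gy)=c_z(x,y)$ for all $g\in G$.

A closed topological disk $B\subset F$ is \emph{large} if $\mu(\Int B)>1-b$. If $z$ misses a large disk $B$, then $\Out(B)$ is a non-empty set of diameter at most one in $\cA_b(z)$. We abbreviate $c_z(\Out(B),\Out(B'))$ to $c_z(B,B')$, and similarly for $d_z$ and $d^0_z$. The proof of the following lemma is postponed to Section~\ref{Sec:bounded}.

\begin{lem}\label{Lem:finite}
Let $B,B'$ be large disks, and let $U$ be a relatively compact open neighborhood of $B\cup B'$. The functions $z\mapsto d^0_z(B,B')$ and $z\mapsto c_z(B,B')$ are locally constant on $X_k(F\setminus(B\cup B'))$, and take finitely many values on $X_k(F\setminus U)$.
\end{lem}

\begin{const}[Base systems]\label{Const:base}
A \emph{base system} is a finite list of pairs $(B_j,U_j)$, where $B_j$ is a smooth large disk and $U_j$ is a relatively compact open neighborhood of $B_j$, such that every $z\in X_k(F)$ misses some $U_j$. We put $B(z)=B_j$ for the least such $j$.

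Every connected open set $O$ with $\mu(O)>1-b$ contains a base system. To see this, let $F^+$ be $F$ if $F$ is compact, and its one-point compactification otherwise. For each $z\in(F^+)^k$, (A2) gives a pair $(B,U)$ with $\overline U\subset O\setminus z$. All tuples near $z$ also miss $\overline U$, and $(F^+)^k$ is compact.
\end{const}

Fix a base system. For $g\in G$ and $z\in X_k(F)$, define
\begin{gather*}
\kappa(g;z)=c_z\big(B(z),gB(g^{-1}z)\big),\qquad \ell(g;z)=d_z\big(B(z),gB(g^{-1}z)\big),\\
E(g)=\sup_z\, d^0_z\big(B(z),gB(g^{-1}z)\big).
\end{gather*}
We apply Lemma~\ref{Lem:finite} to the finitely many pairs $B_i$, $gB_j$, with $U=U_i\cup gU_j$. It shows that $E(g)<\infty$ and that $\kappa(g;\cdot)$ is a bounded Borel function. Note that $E$ depends only on the base system. By equivariance, Lemma~\ref{Lem:count} and \eqref{Eqn:sets}, we have
\begin{gather}
|\kappa(gh;z)-\kappa(g;z)-\kappa(h;g^{-1}z)|\le\Delta+6,\label{Eqn:cocycle}\\
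|\kappa(g;z)|\le\tfrac WL\,\ell(g;z),\qquad \ell(g_1\cdots g_m;z)\le\sum_{i=1}^m\big(E(g_i)+1\big).\label{Eqn:length}
\end{gather}
The last inequality follows from $\ell(g;z)\le E(g)$ and $\ell(gh;z)\le\ell(g;z)+\ell(h;g^{-1}z)+1$.

\subsection{Well-definedness and continuity}
Put
\[
\Psi^\circ(g)=\int_{X_k(F)}\kappa(g;z)\,d\mu^k(z),\qquad \Psi(g)=\lim_{m\to\infty}\frac{\Psi^\circ(g^m)}m.
\]

\begin{prop}\label{Prop:Psi}
The function $\Psi$ is a homogeneous quasimorphism on $G$ which does not depend on the base system. Moreover,
\begin{enumerate}
\item $|\Psi|\le E+1$, and $E$ is bounded near the identity; in particular, $\Psi$ is continuous;
\item $\Psi(g)=0$ if $g$ is the identity on a connected open set of area greater than $1-b$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $G$ preserves $\mu^k$, integrating \eqref{Eqn:cocycle} shows that $\Psi^\circ$ is a quasimorphism. If $B'(\cdot)$ comes from another base system, then $\kappa(g;z)$ changes by at most $2\sup_{z'}|c_{z'}(B(z'),B'(z'))|+2(\Delta+6)$. This is finite by Lemma~\ref{Lem:finite} and is independent of $g$. So $\Psi$ is unchanged.

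(1) The inequality follows from \eqref{Eqn:length}. For each $j$, choose a smooth closed disk $B_j^+$ and an open set $U_j^-$ with $B_j\subset\Int B_j^+$, $B_j^+\subset U_j^-$ and $\overline{U_j^-}\subset U_j$. The conditions
\[
gB_j\subset\Int B_j^+,\qquad g^{-1}\big(\overline{U_j^-}\big)\subset U_j\qquad\text{for all }j
\]
define a neighborhood of the identity. Let $g$ lie in it, and suppose that $z$ misses $U_i$ and $g^{-1}z$ misses $U_j$. Then $z$ misses $U_i\cup U_j^-$, and $\Out(B_j^+)\subset\Out(gB_j)$. Hence $d^0_z(B_i,gB_j)\le d^0_z(B_i,B_j^+)$. By Lemma~\ref{Lem:finite}, the right side is bounded independently of $z$ and $g$. Continuity follows from Lemma~\ref{Lem:cont}.

(2) Choose the base system inside the given open set. Then $g$ fixes every $U_j$ pointwise, so $g^mB(g^{-m}z)=B(z)$ and $\kappa(g^m;z)=0$ for all $m$ and $z$.
\end{proof}

\section{Non-vanishing on a given disk}\label{Sec:nonvanishing}

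This section is devoted to the following theorem.

\begin{thm}\label{Thm:nonzero}
Let $0<b<a<1$, and let $k\ge9$ satisfy $a/(k-1)<1-a$. For every open disk $D\subset F$ of area $a$, there is a counting datum $(b,P_0,W,w)$ with $|P_0|=k$ such that $\Psi$ does not vanish on $\Diff_{\omega,c}(D)$.
\end{thm}

\subsection{Three representatives of a pseudo-Anosov class}

\begin{const}[A thin subsurface and a family of densities]
Take a smooth closed disk $D'\subset D$, and $k-1$ disjoint smooth closed disks of equal area in $\Int D'$, with interiors $H_1,\dots,H_{k-1}$. Put
\[
Y=D'\setminus(H_1\cup\dots\cup H_{k-1}),\qquad H_0=F\setminus D'.
\]
Thus $Y$ is a sphere with $k$ boundary components. We call $H_0,\dots,H_{k-1}$ its \emph{holes}.

Given $\eta>0$, we can arrange that $\mu(D\setminus D')<\eta$ and $\mu(Y)<\eta$. Choose a smooth function $\chi\colon F\to[0,1]$ with compact support in $D$, equal to $1$ on $Y$, with $\int\chi\,d\mu<\eta$. Choose a smooth function $\beta\ge0$ with compact support in $H_1$ and the same integral. For $0<t\le1$, let
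\[
\omega_t=\big(1-(1-t)\chi+(1-t)\beta\big)\,\omega,
\]
and let $\mu_t$ be the associated probability measure. Then $\omega_t=t\omega$ on $Y$, and $\omega_t\le(1+\max\beta)\,\omega$ everywhere. Moreover, $\mu_t$ and $\mu$ differ by less than $\eta$ on every Borel set. Since $a/(k-1)<1-a<1-b$, we may fix $\eta$ so small that, for all $t$ and all $l\ge1$,
\begin{equation}\label{Eqn:areas}
\eta<\mu_t(H_l),\qquad \mu_t(H_l\cup Y)<\mu_t(H_0),\qquad \mu_t(H_0\cup Y)<1-b.
\end{equation}
\end{const}

\begin{const}[The maps $f_1,f_2,f_3$]
For $i=1,2,3$, let $Y_i\subset\Int Y$ be obtained from $Y$ by removing a collar of $\partial Y$. Choose it so that the collar of $\partial D'$ has $\mu$-area $i\mu(Y)/4$ and so that $\mu(Y_i)<\mu(Y)/4$. Let $H_l^i\supset H_l$ be the holes of $Y_i$. Then
\begin{equation}\label{Eqn:labels}
\mu_t(H^i_l\cup Y_i)<\mu_t(H_0^j)\qquad\text{for all $t$, all $l$ and all $i<j$}.
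\end{equation}
For $l=0$ this follows from the choice of the collars, and for $l\ge1$ from \eqref{Eqn:areas}.

Fix a pseudo-Anosov mapping class $\theta$ of $Y$ which is a product of Dehn twists \cite[Chapter~14]{FM12}. The twist curves can be isotoped into $\Int Y_i$, and a Dehn twist has an area-preserving representative in any annular neighborhood of its curve. So $\theta$ has a representative $f_i\in\Diff_{\omega,c}(\Int Y_i)$. Each $f_i$ preserves every $\omega_t$.
\end{const}

Let $P_0$ consist of one point in each $H_l$, and fix a vertex $x_0$. We now work with the measure $\mu_t$. Thus $d$ is the metric of the graph $\cA_b(P_0)$ defined by $\mu_t$, and $G_t$ is the group of $\mu_t$-preserving homeomorphisms which preserve the set $P_0$. For an integer $N\ge1$, our test map is
\[
\varphi=f_1^Nf_2^Nf_3^N.
\]
A constant is called \emph{uniform} if it depends on neither $t$ nor $N$.

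\subsection{Projections to arc and curve graphs}
Let $\Sigma$ be one of $Y,Y_1,Y_2,Y_3$. Its arc and curve graph has as vertices the isotopy classes of essential arcs and curves, with edges given by disjointness; endpoints may move along $\partial\Sigma$. This graph is quasi-isometric to the curve graph \cite[Lemma~2.2]{MM00}, on which pseudo-Anosov classes have positive stable translation length \cite[Proposition~4.6]{MM99}. Hence there is $\tau>0$ such that $\theta^n$ moves every vertex of the arc and curve graph of $Y$ by at least $\tau|n|$. The same holds for $f_i^n$ and $Y_i$.

A \emph{crossing arc} is an arc in $\Sigma$ which meets $\partial\Sigma$ exactly in its endpoints, and whose endpoints lie on different boundary components. Every arc in $F$ joining two different holes contains a crossing arc: take a shortest parameter interval joining the closures of two different holes. For a vertex $x$ of $\cA_b(P_0)$, let $\pi_\Sigma(x)$ be the set of classes of the crossing arcs contained in $x$. It is non-empty and has diameter at most one. It is equivariant under homeomorphisms supported in $\Int\Sigma$.

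\begin{lem}\label{Lem:proj}
Let $x,y$ be vertices of $\cA_b(P_0)$.
\begin{enumerate}
\item If $x\cup y$ misses a connected open set which meets two holes of $\Sigma$, then $\diam(\pi_\Sigma(x)\cup\pi_\Sigma(y))\le2$.
\item In general, $\diam(\pi_\Sigma(x)\cup\pi_\Sigma(y))\le2d(x,y)+2$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), the open set contains a crossing arc, and this arc is disjoint from $x\cup y$. For (2), it suffices to bound the diameter by two when $x$ and $y$ are adjacent. This is clear if they are disjoint. Otherwise they miss a connected open set of area greater than $1-b$. By \eqref{Eqn:areas}, this set is not contained in any $H_l\cup Y$. So it meets two holes of $\Sigma$, and (1) applies.
\end{proof}

\subsection{The axis of $\varphi$ cannot be reversed}
For $r\in\ZZ$, we call the integer interval $[rN,(r+1)N]$ a \emph{block}. Its \emph{label} is the $i\in\{1,2,3\}$ with $i\equiv r+1\pmod 3$. Define $g_n$, $n\in\ZZ$, by $g_0=\mathrm{id}$ and $g_{n+1}=g_nf_i$, where $i$ is the label of the block containing $n$ and $n+1$. Put $\gamma(n)=g_nx_0$, so that $\gamma(n+3N)=\varphi\gamma(n)$. On $Y$, the map $g_n$ represents $\theta^n$. By Lemma~\ref{Lem:proj},
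\begin{equation}\label{Eqn:qg}
\tfrac\tau2|m-n|-1\le d(\gamma(m),\gamma(n))\le|m-n|\max_i d^0(x_0,f_ix_0).
\end{equation}
Thus $\gamma$ is a $\lambda$-quasi-geodesic for a uniform $\lambda$.

\begin{lem}\label{Lem:overlap}
For each $\rho$ there is a uniform integer $C(\rho)$ with the following property. Let $h\in G_t$, and let $I,J$ be blocks with different labels. If $m,m'\in I$ and $n,n'\in J$ satisfy
\[
d(\gamma(m),h\gamma(n))\le\rho,\qquad d(\gamma(m'),h\gamma(n'))\le\rho,
\]
then $|m-m'|\le C(\rho)$ and $|n-n'|\le C(\rho)$.
\end{lem}
\begin{proof}
By \eqref{Eqn:qg}, a bound on one difference gives a bound on the other. Exchanging the two blocks and replacing $h$ by $h^{-1}$ if necessary, we may assume that the labels $i$ of $I$ and $j$ of $J$ satisfy $i<j$. Let $m_0,n_0$ be the left endpoints of $I,J$, and put $h'=g_{m_0}^{-1}hg_{n_0}\in G_t$. Then
\[
d\big(f_i^{m-m_0}x_0,\ h'f_j^{n-n_0}x_0\big)\le\rho,
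\]
and the same holds for $m',n'$.

Fix a vertex $x_j$ in the disk $F\setminus H_0^j$, and put $\rho_j=\rho+d^0(x_0,x_j)$. All the vertices $h'f_j^sx_j$, $s\in\ZZ$, miss the connected open set $h'(H_0^j)$. Since $h'$ preserves $\mu_t$, \eqref{Eqn:labels} shows that this set meets two holes of $Y_i$. By Lemma~\ref{Lem:proj}(1), the union of the projections of these vertices to $Y_i$ has diameter at most two. By Lemma~\ref{Lem:proj}(2),
\[
\tau|m-m'|\le\diam\big(\pi_{Y_i}(f_i^{m-m_0}x_0)\cup\pi_{Y_i}(f_i^{m'-m_0}x_0)\big)\le2(2\rho_j+2)+2.\qedhere
\]
\end{proof}

\begin{lem}\label{Lem:chiral}
For each $\rho$ there is a uniform $N_0(\rho)$ with the following property. If $N\ge N_0(\rho)$, $h\in G_t$, and
\[
d(h\gamma(0),\gamma(m))\le\rho,\qquad d(h\gamma(3N),\gamma(m'))\le\rho,
\]
then $m<m'$.
\end{lem}
\begin{proof}
By the Morse lemma, there are a uniform $\rho'$ and a map $\sigma\colon\{0,\dots,3N\}\to\ZZ$ with $\sigma(0)=m$, $\sigma(3N)=m'$ and $d(h\gamma(n),\gamma(\sigma(n)))\le\rho'$ for all $n$. By \eqref{Eqn:qg}, $|\sigma(n+1)-\sigma(n)|\le C_1$ for a uniform $C_1$. Put $T=C(\rho')+1$ and $C_2=2C_1T$. Assume that $N>4T+2C_2+C_1$.

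Let $J_j\subset[0,3N]$ be the block with label $j$, and let $n\in J_j$. We claim that $\sigma(n)$ is within $C_2$ of a block with label $j$. For a suitable sign, $J_j$ contains $n$, $n\pm T$ and $n\pm2T$. Their images are within $C_2$ of $\sigma(n)$. If the claim fails, the three images lie between two successive blocks with label $j$. Two of them then lie in one block with another label. This contradicts Lemma~\ref{Lem:overlap}.

Distinct blocks with the same label are at distance at least $2N>2C_2+C_1$. So all of $\sigma(J_j)$ lies within $C_2$ of a single block $J_j^*$ with label $j$. Since $J_j$ meets $J_{j+1}$, the blocks $J_j^*$ and $J_{j+1}^*$ are at distance at most $2C_2<N$. By their labels, $J_{j+1}^*$ immediately follows $J_j^*$. Hence $m'-m\ge N-2C_2>0$.
\end{proof}

By the Morse lemma, there is a uniform integer $R$ such that every finite piece of $\gamma$ lies within $R$ of any geodesic joining its endpoints. Put $W=2R+1$. Let $w$ be a geodesic from $x_0$ to $\varphi x_0$, and let $L$ be its length. By \eqref{Eqn:qg}, for all large $N$ we have
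\begin{equation}\label{Eqn:L}
L\ge\tau N\ge2W.
\end{equation}
So $(b,P_0,W,w)$ is a counting datum for $\mu_t$.

\begin{lem}\label{Lem:positive}
If $N$ is larger than a uniform constant, then $c_{P_0}(x_0,\varphi^mx_0)\ge m$ for all $m\ge1$.
\end{lem}
\begin{proof}
The concatenation of $w,\varphi w,\dots,\varphi^{m-1}w$ shows that $d^+(x_0,\varphi^mx_0)\le m(L-W)$. The choice of $R$ gives $d(x_0,\varphi^mx_0)\ge d(x_0,\varphi^{m-1}x_0)+L-2R$, so $d(x_0,\varphi^mx_0)\ge m(L-2R)$.

Let $\alpha$ be a minimizer from $\varphi^mx_0$ to $x_0$. It is a $2W$-quasi-geodesic, and $W$ is uniform. Suppose that $\alpha$ has a subpath $hw$ with $h\in G_t$. By the Morse lemma, the initial point $h\gamma(0)$ of this subpath is uniformly close to some $\gamma(n)$ with $0\le n\le3Nm$. Apply the Morse lemma again, to the part of $\alpha$ after this point and to $\gamma$ run from $n$ down to $0$. It shows that $h\gamma(3N)$ is uniformly close to some $\gamma(n')$ with $n'\le n$. For large $N$ this contradicts Lemma~\ref{Lem:chiral}.

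Thus $\alpha$ has no such subpath, and $d^+(\varphi^mx_0,x_0)=|\alpha|\ge m(L-2R)$. Therefore $c_{P_0}(x_0,\varphi^mx_0)\ge m(W-2R)=m$.
\end{proof}

\subsection{Ishida type argument}

\begin{proof}[Proof of Theorem~\ref{Thm:nonzero}]
Fix $N$ such that \eqref{Eqn:L} and Lemma~\ref{Lem:positive} hold for all $t$. Choose a base system whose disks satisfy $\mu(F\setminus\Int B_j)<b/(1+\max\beta)$. It is a base system for every $\mu_t$. The constant $E_0=\max_iE(f_i)$ is defined by $d^0$, so it is uniform. Let $\kappa$ and $\Psi_t$ be associated with $\mu_t$ and the datum above. By \eqref{Eqn:length} and \eqref{Eqn:L},
\begin{equation}\label{Eqn:error}
\frac{|\kappa(\varphi^m;z)|}m\le\frac WL\cdot3N(E_0+1)\le C_3:=\frac{3W(E_0+1)}\tau
\end{equation}
for all $m$ and $z$. We distinguish three kinds of configurations.

\emph{Case 1: $z$ meets $Y$.} These configurations have measure at most $kt\mu(Y)$, and for them we use \eqref{Eqn:error}.

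In the other two cases, $\varphi$ fixes $z$, so $\kappa(\varphi^m;z)=c_z(B(z),\varphi^mB(z))$.

\emph{Case 2: $z$ misses $Y$ and has two points in one hole.} This hole contains a vertex $v$, which is fixed by $\varphi$. So $|\kappa(\varphi^m;z)|\le2d_z(v,\Out(B(z)))$ for all $m$, and $\kappa(\varphi^m;z)/m\to0$.

\emph{Case 3: $z$ has one point in each hole.} By \eqref{Eqn:areas}, these configurations have measure at least $k!\,\eta^k$. By (A2), there is a $\mu_t$-preserving diffeomorphism $h$ supported in the holes with $hP_0=z$. It commutes with $\varphi$. For $y\in\Out(B(z))$, \eqref{Eqn:sets} and Lemma~\ref{Lem:positive} give
\[
\kappa(\varphi^m;z)\ge c_z(hx_0,\varphi^mhx_0)-4d_z(y,hx_0)-2\ge m-4d_z(y,hx_0)-2.
\]
Hence $\liminf_m\kappa(\varphi^m;z)/m\ge1$.

Fatou's lemma applies because of \eqref{Eqn:error}, and it gives
\[
\Psi_t(\varphi)\ge k!\,\eta^k-C_3\,kt\mu(Y).
\]
This is positive for small $t$. Fix such a $t$. By (A1), a diffeomorphism $\psi$ supported in $D$ carries $\omega_t$ to $\omega$. Then $(b,\psi P_0,W,\psi w)$ is a counting datum for $\mu$. Its quasimorphism takes the value $\Psi_t(\varphi)>0$ at $\psi\varphi\psi^{-1}\in\Diff_{\omega,c}(D)$.
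\end{proof}

\section{Exact thresholds and non-simplicity}\label{Sec:main}

\subsection{The quasimorphisms $q_b$}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
Choose numbers $1>a_1>a_2>\cdots$ tending to $b$, and $k\ge9$ with $a_1/(k-1)<1-a_1$. Choose open disks $D_n$ of area $a_n$. Apply Theorem~\ref{Thm:nonzero} to $D_n$, with $a_{n+1}$ in place of $b$. We obtain a quasimorphism $\Psi_n$ and an element $\varphi_n\in\Diff_{\omega,c}(D_n)$ with $\Psi_n(\varphi_n)\ne0$. By Proposition~\ref{Prop:Psi}(2), $\Psi_n(\varphi_m)=0$ for $m>n$.

Choose $\epsilon_n>0$ inductively so that
\[
\epsilon_n(1+\df(\Psi_n))\le2^{-n},\qquad \epsilon_n|\Psi_n(\varphi_m)|\le2^{-n}\epsilon_m|\Psi_m(\varphi_m)|\quad(m<n).
\]
Put $q_b=\sum_n\epsilon_n\Psi_n$. A base system for $b$ is also a base system for each $a_{n+1}$. So $|\Psi_n|\le E+1$ for a single function $E$, which is finite everywhere and bounded near the identity. Hence the series converges pointwise to a homogeneous quasimorphism, and $q_b$ is continuous by Lemma~\ref{Lem:cont}.

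If $g$ is the identity on a connected open set of area greater than $1-b$, then $\Psi_n(g)=0$ for all $n$. This proves the last assertion of the theorem, and hence (1).

The choice of the $\epsilon_n$ gives $|q_b(\varphi_m)|\ge\frac12\epsilon_m|\Psi_m(\varphi_m)|>0$. If $\mu(D)>b$, choose $m$ with $a_m<\mu(D)$. By (A3), $\varphi_m$ is conjugate to an element of $\Diff_{\omega,c}(D)$. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:dim}]
Let $q=\sum_{i=1}^r s_iq_{b_i}$, where $b_1<\dots<b_r<\mu(D)$ and $s_1\ne0$. On a subdisk of $D$ whose area is slightly greater than $b_1$, we have $q=s_1q_{b_1}$. So $q$ is non-zero on $\Diff_{\omega,c}(D)$. It vanishes on all disks of area at most $b_1$, so by (A4) it is not a homomorphism on $\Diff_{\omega,c}(D)$. For compact $F$, (A4) also gives $\Diff_{\omega,c}(D)\subset\Diff_\omega(F,\partial F)_0$.
\end{proof}

\begin{rmk}\label{Rmk:sharp}
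Every continuous homogeneous quasimorphism $q$ on $G$ vanishes on all disks of sufficiently small area, as was observed in \cite{EPP12}. Indeed, if a disk $D_0$ has small enough diameter, then $q$ is bounded on the subgroup $\Homeo_{\mu,c}(D_0)$, and so vanishes there. By (A3), it vanishes on every disk of area at most $\mu(D_0)$.
\end{rmk}

\subsection{The homomorphism $\Phi$}

\begin{proof}[Proof of Theorem~\ref{Thm:nonsimple}]
Choose smooth closed disks $Z_n\subset D$ shrinking to a point, with $Z_{n+1}\subset\Int Z_n$ and $\mu(Z_{n+1})<\mu(Z_n)/2$. By (A2), there are open disks $D_n\subset Z_n\setminus Z_{n+1}$ with $\mu(D_n)>\mu(Z_{n+1})$. If $\mu(F)<\infty$, put $F_n=F$. Otherwise, let $F_1\subset F_2\subset\cdots$ be an exhaustion of $F$ by connected, relatively compact open sets containing $Z_1$.

Apply Theorem~\ref{Thm:main} to $F_n$, after normalizing its area, with a threshold strictly between the areas of $Z_{n+1}$ and $D_n$. We obtain a homogeneous quasimorphism $\nu_n$ on $\Homeo_\mu(F_n)$ and an element $\varphi_n\in\Diff_{\omega,c}(D_n)$, such that $\nu_n(\varphi_n)\neq0$ and $\nu_n$ vanishes on all maps supported in $Z_{n+1}$. Rescale $\nu_n$ so that $\df(\nu_n)\le1$ and $0<\nu_n(\varphi_n)\le1$.

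For $g\in\Gamma$, the number $\nu_n(g)$ is defined for all large $n$. Since the defects are bounded,
\[
\Phi(g)=\big[(\nu_n(g))_n\big]\in\RR^\NN/\ell^\infty
\]
defines a homomorphism.

For any integers $m_n$, the product $g=\prod_n\varphi_n^{m_n}$ belongs to $\Homeo_{\mu,c}(D)$, because the supports are disjoint and shrink to a point. The factors commute, and the product of those with index greater than $n$ is supported in $Z_{n+1}$. Hence
\[
\nu_n(g)=\sum_{i\le n}m_i\,\nu_n(\varphi_i).
\]
Given $(r_n)\in\RR^\NN$, we can therefore choose the $m_n$ inductively so that $|\nu_n(g)-r_n|\le1$ for all $n$. This proves the surjectivity.

A subgroup containing $\Homeo_{\mu,c}(D)$ is non-abelian and has a non-trivial abelian quotient. So it is neither perfect nor simple. Finally, on a compact surface, $\Homeo_{\mu,c}(D)$ lies in the kernel of the mass flow. Indeed, by the Alexander trick its elements are isotopic to the identity through area-preserving homeomorphisms supported in $D$; see \cite{Fat80}.
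\end{proof}

\section{Boundedness of the cocycle $\kappa$}\label{Sec:bounded}

It remains to prove Lemma~\ref{Lem:finite}. It plays the role of the word-length estimate in \cite{KM24}. No compactification of $X_k(F)$ is needed here, because configurations with two nearby points contribute nothing.

\begin{proof}[Proof of Lemma~\ref{Lem:finite}]
Put $O=F\setminus(B\cup B')$. We show that both functions depend only on the list of components of $O$ which contain the points of $z$.

If two points of $z$ lie in one component, that component contains a vertex. This vertex belongs to $\Out(B)\cap\Out(B')$, so both functions vanish. Otherwise, the points of $z$ lie in $k$ distinct components. By (A2), any other configuration with the same list is the image of $z$ under an element of $\Diff_{\omega,c}(O)$. This element fixes $B$ and $B'$, so the values agree by equivariance. In particular, both functions are locally constant.

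It remains to see that only finitely many components of $O$ meet $F\setminus U$. Since $F$ is connected, each component of $O$ has a frontier point in $B\cup B'$, and so meets $U$. If it also meets $F\setminus U$, then it meets the frontier of $U$. This frontier is a compact subset of $O$, and so it meets only finitely many components.
\end{proof}

\begin{thebibliography}{CHMSS22}

\bibitem[Ban78]{Ban78} A.~Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. 53 (1978).

\bibitem[BF02]{BF02} M.~Bestvina and K.~Fujiwara, \emph{Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. 6 (2002).

\bibitem[BH99]{BH99} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BHW22]{BHW22} J.~Bowden, S.~Hensel and R.~Webb, \emph{Quasi-morphisms on surface diffeomorphism groups}, J. Amer. Math. Soc. 35 (2022).

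\bibitem[BKMS25]{BKMS25} M.~Brandenbursky, J.~K\k{e}dra, M.~Marcinkowski and E.~Shelukhin, \emph{On quasimorphisms and distortion in homeomorphism groups}, arXiv:2512.15375.

\bibitem[B\"ok26]{Bok26} L.~B\"oke, \emph{Non-orientable surfaces have stably unbounded homeomorphism group}, arXiv:2602.10707.

\bibitem[Bow14]{Bow14} B.~Bowditch, \emph{Uniform hyperbolicity of the curve graphs}, Pacific J. Math. 269 (2014).

\bibitem[Bra26]{Bra26} M.~Brandenbursky, \emph{Quasimorphisms and bounded cohomology of transformation groups of nonorientable surfaces}, arXiv:2611.02847.

\bibitem[Cal09]{Cal09} D.~Calegari, \emph{scl}, MSJ Memoirs 20, 2009.

\bibitem[CHMSS22]{CHMSS22} D.~Cristofaro-Gardiner, V.~Humili\`ere, C.~Y.~Mak, S.~Seyfaddini and I.~Smith, \emph{Quantitative Heegaard Floer cohomology and the Calabi invariant}, Forum Math. Pi 10 (2022).

\bibitem[CHMSS]{CHMSS} D.~Cristofaro-Gardiner, V.~Humili\`ere, C.~Y.~Mak, S.~Seyfaddini and I.~Smith, \emph{Subleading asymptotics of link spectral invariants and homeomorphism groups of surfaces}, arXiv:2206.10749.

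\bibitem[CHS24]{CHS24} D.~Cristofaro-Gardiner, V.~Humili\`ere and S.~Seyfaddini, \emph{Proof of the simplicity conjecture}, Ann. of Math. 199 (2024).

\bibitem[EP03]{EP03} M.~Entov and L.~Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003).

\bibitem[EPP12]{EPP12} M.~Entov, L.~Polterovich and P.~Py, \emph{On continuity of quasi-morphisms for symplectic maps}, arXiv:0904.1397.

\bibitem[Fat80]{Fat80} A.~Fathi, \emph{Structure of the group of homeomorphisms preserving a good measure on a compact manifold}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\bibitem[FM12]{FM12} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Fuj98]{Fuj98} K.~Fujiwara, \emph{The second bounded cohomology of a group acting on a Gromov-hyperbolic space}, Proc. London Math. Soc. 76 (1998).

\bibitem[GG04]{GG04} J.-M.~Gambaudo and \'E.~Ghys, \emph{Commutators and diffeomorphisms of surfaces}, Ergodic Theory Dynam. Systems 24 (2004).

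\bibitem[HPW15]{HPW15} S.~Hensel, P.~Przytycki and R.~Webb, \emph{1-slim triangles and uniform hyperbolicity for arc graphs and curve graphs}, J. Eur. Math. Soc. 17 (2015).

\bibitem[Ish14]{Ish14} T.~Ishida, \emph{Quasi-morphisms on the group of area-preserving diffeomorphisms of the 2-disk via braid groups}, arXiv:1204.4056.

\bibitem[JW25]{JW25} Y.~Jia and R.~Webb, \emph{Balanced curves, quasimorphisms, and the equator conjecture}, arXiv:2511.22698.

\bibitem[KM24]{KM24} K.~Kim and S.~Maruyama, \emph{Quasimorphisms on the group of density preserving diffeomorphisms of the M\"obius band}, arXiv:2412.18466.

\bibitem[KM25]{KM25} K.~Kim and S.~Maruyama, \emph{The Euler class and flux homomorphisms under non-orientability}, arXiv:2508.12874.

\bibitem[LeR10]{LeR10} F.~Le~Roux, \emph{Simplicity of $\mathrm{Homeo}(\mathbb D^2,\partial\mathbb D^2,\mathrm{Area})$ and fragmentation of symplectic diffeomorphisms}, J. Symplectic Geom. 8 (2010).

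\bibitem[MM99]{MM99} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).

\bibitem[MM00]{MM00} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\end{thebibliography}

\end{document}
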